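\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[text={6in,8.5in},centering]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
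\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\spin}{\operatorname{spin}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fil}{\operatorname{Fil}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Derived Hecke operators and abelian varieties]{Derived Hecke operators and the cohomology of moduli of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Venkatesh's conjecture on the motivic origin of derived Hecke operators for the symplectic cusp forms of regular weight on $\SL_g(\ZZ)$ with nonzero central $L$-value, for every even $g\geq4$, at the primes $p>2g+1$ where the residual Galois representation is irreducible. The motivic classes arise from the extension of interior cohomology by weight-zero cohomology for a local system on the moduli space $\cA_g$ of principally polarized abelian varieties. They are higher Chow cycles, and they span a space of the rank predicted by Beilinson. Our main result is an explicit reciprocity law: for a set of primes $q$ of density one, the derived Hecke operators at $q$ are the reductions of these classes modulo $q$.
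\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Let $g=2m\geq4$, and let $\pi$ be an everywhere unramified cuspidal automorphic representation of $\mathrm{PGL}_g$ over $\QQ$. We assume throughout that
\begin{enumerate}
\item[(i)] $\pi$ is symplectic, i.e., $L(s,\pi,\wedge^2)$ has a pole at $s=1$;
\item[(ii)] $\pi$ is cohomological for an algebraic representation $W$ of regular highest weight;
\item[(iii)] $L(\frac12,\pi)\neq0$.
\end{enumerate}
The Hecke eigenvalues of $\pi$ generate a number field $F\subset\RR$ and cut out a summand
\[
H_\pi^*\subseteq H^*(\SL_g(\ZZ);W\otimes F),\qquad \dim H_\pi^{m^2+i}=2\binom{m-1}{i}.
\]
Venkatesh conjectured that such binomial coefficients come from an action of motivic cohomology, which is defined over $F$ and is computed $p$-adically by derived Hecke operators \cite{Ven}. We prove this for $\pi$, by finding the motivic classes in the cohomology of the moduli space $\cA_g$ of principally polarized abelian varieties.

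We first recall the two sides of the conjecture. Fix a prime $\fp\mid p$ of $F$ and a sufficiently large finite extension $K$ of $F_\fp$, with ring of integers $\cO$. Let $q\equiv1\bmod p^r$ be a prime and $\alpha\colon\FF_q^\times\to\ZZ/p^r$ a character. The $k$th Hecke correspondence at $q$ parametrizes pairs of lattices $Y\subset Y'$ with $Y'/Y\cong\FF_q^k$, and it carries a class $\alpha(\det(Y'/Y))$ of degree one. The \emph{derived Hecke operator} $T_{q,k,\alpha}$ pulls back from $Y'$, multiplies by this class, and pushes forward to $Y$. It acts on cohomology modulo $p^r$ and raises degree by one.

On the other side, let $\rho$ be the $g$-dimensional Galois representation over $K$ attached to $\pi$, normalized to have weight one. Let $S=H^1_f(\QQ,\ad^0\rho(1))$ be the Bloch--Kato Selmer group. For $\Phi=\rho(\Fr_q)$, the image of geometric Frobenius, define matrices $t_k$ by
\begin{equation}\label{eq:tk}
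\sum_k t_kz^k=\det(1+z\Phi)\,\frac{z\Phi}{1+z\Phi}.
\end{equation}
Restricting an integral class in $S$ to $q$ and taking its trace against $t_k$ gives an element of $H^1(\FF_q,\cO(1))=\FF_q^\times\otimes\cO$. Applying $\alpha$ gives a functional $[q,k,\alpha]$ on $S$, defined modulo $p^r$, as in \cite[\S1.5]{Ven}.

We write $O(p^r)$ for an error in $p^r\Lambda$, where $\Lambda$ is a lattice independent of $q$, $r$, and $\alpha$. We call $\fp$ \emph{admissible} if $p>2g+1$ and the reduction $\bar\rho$ is absolutely irreducible.

\begin{theorem}\label{thm:main}
There is an $(m-1)$-dimensional $F$-vector space $L_\pi$ of higher Chow cycles on a smooth projective variety over $\QQ$, and a graded action of $\bigwedge^*L_\pi^\vee$ making $H_\pi^*$ a free module, with the following property. For each admissible $\fp$, the \'etale regulator gives a map $\reg_\fp\colon L_\pi\to S$, and
\[
T_{q,k,\alpha}=[q,k,\alpha]\circ\reg_\fp+O(p^r)\qquad\text{on }H_\pi^*\otimes_FK
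\]
for all $k$ and $\alpha$, and all $q$ outside a set of density zero.
\end{theorem}

\noindent The right side is an element of $L_\pi^\vee\otimes K$, acting through the exterior algebra. Neither $L_\pi$ nor the action depends on $\fp$. We obtain the rationality conjecture of \cite[\S1.3]{Ven} for $\pi$.

\begin{corollary}\label{cor:ven}
Let $\fp$ be admissible. There is a unique action of $\bigwedge^*S^\vee$ on $H_\pi^*\otimes K$ in which $[q,k,\alpha]$ acts as $T_{q,k,\alpha}+O(p^r)$ for $q$ outside a set of density zero. Every element of $S^\vee$ that takes values in $F$ on motivic classes, or just on $\reg_\fp(L_\pi)$, preserves the rational cohomology $H_\pi^*$.
\end{corollary}

\begin{remark}\label{rem:scope}
The conjecture is stated in \cite{Ven} for constant coefficients, and we use its extension to algebraic coefficients. Regularity of $W$ is essential to our proof. It is also assumed there that the $p$-adic regulator is an isomorphism. We neither use nor prove this. In particular, we show that $\bigwedge^*L_\pi^\vee$ acts freely, but not that $\bigwedge^*S^\vee$ does. The latter is equivalent to the bijectivity of $\reg_\fp\otimes K$. Through \cite{Tai}, our results rely on Arthur's endoscopic classification \cite{Art}.

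The first examples are the cusp forms $\Delta_{19,7}$, $\Delta_{21,5}$, $\Delta_{21,9}$, and $\Delta_{21,13}$ on $\mathrm{PGL}_4$, whose central values are nonzero \cite[\S9.3]{CL}. In higher rank, (iii) is expected for most $\pi$ with root number $1$. For every $\pi$, the primes $p$ below an admissible $\fp$ have positive density, by \cite{PT} and \cite[Proposition~5.3.2]{BLGGT}.
\end{remark}

The space $L_\pi$ comes from weight-zero cohomology. With constant coefficients, $W_0H_c^*(\cA_g)$ is built from the cohomology of general linear groups over $\ZZ$, and for $g=3$ it is glued to a tautological class by $\zeta(3)$ \cite{BCGP}. Pal and Payne showed that weight-zero cohomology acts freely on all of $\bigoplus_gH_c^*(\cA_g)$, and conjectured that such gluings account for all multiple zeta values \cite{PP}. Our starting point is the corresponding question for cusp forms.

Write $\ad^+\rho\subset\ad^0\rho$ for the traceless endomorphisms that are self-adjoint for the symplectic form. It is the primitive part of $(\wedge^2\rho)(1)$.

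\begin{theorem}\label{thm:extension}
There is a local system $\VV$ on $\cA_g$ and a Hecke summand $\cE\subseteq H_c^{2m^2+2}(\cA_g;\VV)$ whose weight filtration is an extension
\[
0\longrightarrow L_\pi^\vee\longrightarrow\cE\longrightarrow(F\oplus M)(-1)\longrightarrow0.
\]
Here $L_\pi^\vee=W_0\cE$, and $M$ is pure of weight zero, with a Lefschetz pairing defined over $F$. The extension splits over $F(-1)$, and over $M(-1)$ it is given by the regulators of $L_\pi$. Moreover:
\begin{enumerate}
\item The Beilinson regulator $L_\pi\otimes_F\RR\to\Ext^1_{\mathrm{MHS}}(M\otimes_F\RR,\RR(1))$ is an isomorphism.
\item For admissible $\fp$, there is a Galois-equivariant isometry $\iota\colon\ad^+\rho\to M\otimes_FK$, where $\ad^+\rho$ has the trace form.
\end{enumerate}
\end{theorem}

\noindent The map $\reg_\fp$ is defined using $\iota$. Since $\iota$ is an isometry, this identification cannot hide an unknown $p$-adic scalar.

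Venkatesh proved his conjecture for tori. For semisimple groups, he constructed the action of $S^\vee$ by Taylor--Wiles patching, under hypotheses on Galois representations for torsion classes \cite{Ven}. Related $p$-adic actions come from derived deformation rings \cite{GV,Mol}. These constructions do not address rational structures. An archimedean form of the conjecture is due to Prasanna and Venkatesh \cite{PV}, and the analog for coherent cohomology in weight one is known for dihedral forms \cite{DHRV}. We are not aware of an earlier proof of the conjecture for cusp forms on $\GL_g$ with $g>2$.

The idea of constructing mixed motives from the boundary of a Shimura variety is due to Harder \cite{Har}. The closest precedent for Theorem~\ref{thm:extension} is the work of Caspar \cite{Cas} and Davidescu--Scholl \cite{DS} on Hilbert modular varieties, where the role of $L_\pi$ is played by the units of a totally real field.

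The proof of Theorem~\ref{thm:main} has three steps. First, restriction from $\GL_{2g}(\ZZ)$ to $\GL_g(\ZZ)\times\GL_g(\ZZ)$ gives a rational coproduct on cuspidal cohomology. It is a version with coefficients of the coproduct on Steinberg homology in \cite{BCGP,PP}. Derived Hecke operators are coderivations, and so are determined by their values in the lowest degree.

Second, we reduce $\cA_g$ modulo $q$. The Hecke correspondence breaks into pieces $h_0,\ldots,h_g$, and the commutator of $h_k$ with the Hodge class is divisible by $q-1$. The quotient produces a Tate class in $M$. We show that the obstruction to lifting this class to a Tate class in $\cE$ is the $k$th derived Hecke operator; see Proposition~\ref{prop:local}.

Third, we identify this Tate class in terms of $t_k$. Frobenius cannot do this, since it fixes all Tate classes. We pass instead to congruent local systems, for which Frobenius has distinct eigenvalues, and take a $p$-adic limit of traces; see Proposition~\ref{prop:isometry}.

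\section{The exterior algebra action}\label{sec:action}

In this section we construct a rational exterior algebra action on $H_\pi^*$ that contains the derived Hecke operators. Hypothesis (iii) is not used here.

\subsection{Conventions}

A family of vectors in a finite-dimensional $K$-vector space is $O(a)$ if it lies in $a\Lambda$ for a fixed lattice $\Lambda$, and is \emph{bounded} if it is $O(1)$. Let $C$ be a complex of torsion-free $\cO$-modules with finitely generated cohomology. Then $H^*(C)/p^r\to H^*(C/p^r)$ is injective, and its cokernel has exponent bounded independently of $r$. Hence an endomorphism of $H^*(C/p^r)$ determines a bounded endomorphism of $H^*(C)\otimes K$, up to $O(p^r)$. In such estimates we may ignore finitely many primes $q$.

Fix a basis of $\ZZ_p(1)$. A prime $\fq\mid q$ of $\overline\QQ$ identifies $\FF_q^\times\otimes\ZZ_p$ with $\ZZ_p(1)/(q-1)=\ZZ_p/(q-1)$. Every $\alpha$ factors through the resulting character of $\FF_q^\times$, so it suffices to treat this one. We write $\dot T_k$ for the corresponding derived Hecke operator, which is defined up to $O(q-1)$.

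Let $\Gamma$ be $\Sp_{2g}(\ZZ)$ or $\GL_{2g}(\ZZ)$. Let $P$ be the Siegel parabolic or the parabolic of type $(g,g)$, respectively, and write $\Gamma_P=\overline\Gamma_P\ltimes N(\ZZ)$ for its integral points. For an irreducible algebraic representation $V$, the theorems of van Est and Kostant give
\begin{equation}\label{eq:kostant}
H^*(\Gamma_P;V)=\bigoplus_wH^{*-\ell(w)}(\overline\Gamma_P;V_w),
\end{equation}
where $w$ runs over the Kostant representatives \cite[III.3]{BW}. Let $t$ be a diagonal matrix with entries in $\{1,q\}$, and in the symplectic case let it be a similitude. A class of degree one modulo $q-1$ on the Hecke correspondence of $t$ for $\overline\Gamma_P$ defines derived Hecke operators for both $\Gamma_P$ and $\overline\Gamma_P$.

\begin{lemma}\label{lem:levi}
Let $B$ be a generalized eigenspace in \eqref{eq:kostant} for the Hecke operators of the Levi factor, contained in a single summand. Up to $O(q-1)$, the two derived Hecke operators preserve $B$ and agree on it.
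\end{lemma}

\begin{proof}
The space $B$ is cut out by Hecke operators at finitely many primes, and these commute with the operators at other primes $q$. So $B$ is preserved, and we may compute on the $E_2$-page of the Hochschild--Serre spectral sequence. The matrix $t$ acts trivially on the coefficients and on $N(\ZZ_p)$ modulo $q-1$. Restriction from $N(\ZZ)$ to a subgroup of index $q^a$ is an isomorphism on cohomology, and transfer is $q^a$ times its inverse. Since $q^a\equiv1$, the operator induced on $E_2$ is the one for $\overline\Gamma_P$.
\end{proof}

\subsection{Representations at the real place}\label{sec:real}

The representation $\pi_\infty$ is induced from $m$ discrete series of $\GL_2(\RR)$. Its infinitesimal character is $\{\pm w_i/2\}$, for odd integers $w_1>\cdots>w_m>0$. Regularity of $W$ means that $w_i-w_{i+1}\geq4$ and $w_m\geq3$.

Write $H_\pi^*=H^+\oplus H^-$ for the decomposition under $\GL_g(\ZZ)/\SL_g(\ZZ)$. Twisting the $m$ discrete series by characters $|\det|^{s_i}$ deforms $\pi_\infty$. The resulting self-extensions give an action of $\bigwedge^*\CC^m$ on $H^*(\mathfrak{gl}_g,\mathrm O_g;\pi_\infty\otimes W)$, which is free on one generator of degree $m^2$; see \cite[III.3 and III.5]{BW} and \cite[\S3]{PV}. The same holds after twisting $W$ by the sign character. The vector $(1,\ldots,1)$ acts as $d\log|\det|$, and passing to the quotient by it gives
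\begin{equation}\label{eq:free}
H^\pm\otimes\CC\cong\textstyle\bigwedge^*\bigl(\CC^m/\CC(1,\ldots,1)\bigr),
\end{equation}
shifted in degree by $m^2$.

We use two representations $I$, obtained by normalized induction from $P$. The table gives the inducing data, the infinitesimal character of an algebraic representation $V$, a Levi subgroup $G_0$ of a $\theta$-stable parabolic, and an integer $R$.
\[
\begin{array}{c|c|c|c|c}
 & I & V & G_0 & R\\ \hline
\Sp_{2g} & \pi_\infty|\det|^{-1/2} & \{(w_i\pm1)/2\} & \mathrm U(1,1)^m & 2m^2\\
\GL_{2g} & \pi_\infty|\det|^{-1}\otimes\pi_\infty & \{1\pm w_i/2,\ \pm w_i/2\} & \GL_2(\CC)^m & 4m^2-m
\end{array}
\]
The representations $V$ exist because $W$ is regular. Let $J\subset I$ be the Langlands submodule. Let $Z$ be the Harish-Chandra module of functions on the flag manifold of $G_0$, which is $\mathbb P^1(\RR)^m$ or $\mathbb P^1(\CC)^m$. We write $H^*(I)$ for relative Lie algebra cohomology with coefficients in $I\otimes V$, and $H^*(Z)$ for that of $G_0$ with coefficients in $Z$, and similarly for other modules.

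\begin{lemma}\label{lem:induction}
There is an exact functor $\cR$ from Harish-Chandra modules for $G_0$ with trivial infinitesimal character to those for $\Sp_{2g}(\RR)$ or $\GL_{2g}(\RR)$, which takes $\CC\subset Z$ to $J\subset I$. There are natural isomorphisms $H^{R+i}(\cR Z')\cong H^i(Z')$.
\end{lemma}

\begin{proof}
Take for $\cR$ the twist by the character of $G_0$ determined by $V$, followed by cohomological induction. The parameter is in the good range, so $\cR$ is exact and preserves standard modules and their Langlands submodules \cite[Chapters~VIII and XI]{KV}. The Langlands parameter of $\cR\CC$ is that of $J$, by \cite[Theorem~6.16]{VZ}. The last assertion follows from Frobenius reciprocity, as in \cite[\S5]{VZ}: in Kostant's formula, only the extreme summand has the required infinitesimal character.
\end{proof}

\subsection{The coalgebra structure}

\begin{proposition}\label{prop:action}
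There is an $F$-vector space $E$ of dimension $m-1$ and a graded action of $\bigwedge^*E$ for which $H^+$ and $H^-$ are free of rank one. For every $\fp$, the operator $\dot T_k$ is multiplication by an element of $E\otimes K$, up to $O(q-1)$.
\end{proposition}

\begin{proof}
Take $\Gamma=\GL_{2g}(\ZZ)$, and localize at the Hecke eigenvalues of $\pi|\det|^{-1}\boxplus\pi$. By the Jacquet--Shalika uniqueness theorem, two summands $B$ and $B'$ of \eqref{eq:kostant} survive, one for each ordering of the factors. Let $B$ correspond to $I$. Its coefficient module is $(W\otimes\det^{1-m})\boxtimes(W\otimes\det^m)$, so $B\cong H^+\otimes H^-$, up to the order of the factors and a shift. Set
\[
\cH:=B\cap\operatorname{im}\bigl(H^*(\Gamma;V\otimes F)\to H^*(\Gamma_P;V\otimes F)\bigr).
\]

We first compute $\cH\otimes\CC$. By \cite[Theorems~14 and 18]{Fra}, the localized cohomology of $\Gamma$ is that of a module of automorphic forms with a two-step filtration. The submodule is the residual representation $J$. The quotient is detected by the other exponent of the constant term, and its cohomology is $B'$. Hence $\cH\otimes\CC$ is the image of
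\[
H^*(J)\longrightarrow H^*(I)=\textstyle\bigwedge^*\CC^m\otimes\bigwedge^*\CC^m\longrightarrow B\otimes\CC.
\]
For one factor $\GL_2(\CC)$, the algebra $H^*(\CC)$ is exterior on classes of degrees one and three. The map to $H^*(Z)$ is restriction to the diagonal torus, which is injective in degrees at most one and zero in higher degrees. By Lemma~\ref{lem:induction}, the first arrow therefore has rank $2^m$, and its image contains $1\otimes1$.

Now deform both copies of $\pi_\infty$ by the same $s\in i\RR^m$. The Langlands submodule $J_s\subset I_s$ is the image of an intertwining operator that is analytic in $s$. It is cohomologically induced from a character of $G_0$, so its restriction to the maximal compact subgroup is independent of $s$. Thus $J_s$ is an analytic family of submodules, and the image of $H^*(J)$ is stable under $s\otimes1+1\otimes s$. Counting dimensions, we see that $\cH\otimes\CC$ is the image of the coproduct of the exterior algebra \eqref{eq:free}.

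Choose generators of $H^\pm$ over $F$ in the lowest degree, and regrade so that this degree is zero. The counits then give isomorphisms $H^+\leftarrow\cH\to H^-$. Using them, the inclusion $\cH\subset H^+\otimes H^-$ becomes a coproduct $\Delta$ on $\cH$, defined over $F$. Let $E$ be the degree-one part. The canonical coalgebra map $\cH\to\bigwedge^*E$ is an isomorphism, since it is one over $\CC$. This defines the action.

It remains to treat $\dot T_k$. Let $Y_1\subset Y=\ZZ^{2g}$ be the sublattice fixed by $P$, with quotient $Y_2$. A lattice $Y'\supset Y$ determines $Y_i'\supset Y_i$, and
\[
\det(Y'/Y)=\det(Y_1'/Y_1)\otimes\det(Y_2'/Y_2).
\]
By the double coset formula and Lemma~\ref{lem:levi}, the $k$th derived Hecke operator of $\Gamma$ restricts on $B$ to
\[
\sum_{i+i'=k}\bigl(\dot T_i\otimes T_{i'}+T_i\otimes\dot T_{i'}\bigr)+O(q-1),
\]
with Koszul signs. The ordinary operator $T_i$ acts on $H^+$ and $H^-$ by the same bounded scalar, and $T_0=1$. By induction on $k$, the operator $\dot T_k\otimes1+1\otimes\dot T_k$ preserves $\cH$ up to $O(q-1)$. Applying the counits shows that $\dot T_k$ is compatible with the identification $H^+\cong H^-$, and that
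\[
\Delta\dot T_k=(\dot T_k\otimes1+1\otimes\dot T_k)\Delta+O(q-1).
\]
This is a fixed system of linear equations, so $\dot T_k$ is within $O(q-1)$ of a coderivation of degree one. A coderivation of $\bigwedge^*E$ is determined by its projection to $E$. One of degree one is therefore multiplication by its value on $1$.
\end{proof}

\section{The weight-zero extension}\label{sec:extension}

From now on $\Gamma=\Sp_{2g}(\ZZ)$. In this section we construct $\cE$ and $L_\pi$, and prove all of Theorem~\ref{thm:extension} except part (2).

\subsection{The local system and the cusp}\label{sec:cusp}

For a dominant weight $\nu$, let $\VV_\nu$ be the associated local system on $\cA_g$, of weight $|\nu|$. Set $\delta=(g,\ldots,1)$, and define $\nu$, $b$, and $j$ by
\[
\nu+\delta=\Bigl(\frac{w_1+1}2,\frac{w_1-1}2,\ldots,\frac{w_m+1}2,\frac{w_m-1}2\Bigr),\qquad b=2m^2,\qquad j=\sum_i\frac{w_i-1}2.
\]
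Then $\dim\cA_g=b+m$ and $b+|\nu|=2j$. We set $\VV=\VV_\nu(j)\otimes F$, so that the intersection cohomology $\IH^{b+i}$ of the Satake compactification with coefficients in $\VV$ is pure of weight $i$. We suppress extension of scalars from the notation. The interior cohomology $H_!^*$, the image of $H_c^*\to H^*$, is a subquotient of $\IH^*$.

Let $\cG$ be the Galois group of the maximal extension of $\QQ$ unramified outside $p$ and $\infty$, and let $\chi$ be the cyclotomic character. Each system $\psi'$ of Hecke eigenvalues for $\Sp_{2g}$ considered below has a standard Galois representation $r_{\psi'}$ of dimension $2g+1$ \cite{Art,Sch}. Let $\psi$ be the system with standard parameter $\pi|\det|^{1/2}\boxplus\pi|\det|^{-1/2}\boxplus1$, so that
\[
r_\psi=\rho\oplus\rho^\vee\oplus1.
\]
A subscript $\psi'$ denotes a generalized eigenspace. We use the following result; see \cite[\S1.3, Theorems~4.7.2 and 7.1.3]{Tai}.

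\begin{theorem}[Ta\"ibi]\label{thm:taibi}
Suppose $\psi'$ occurs in intersection cohomology with coefficients in $\VV_{\nu'}(j)$. Then $r_{\psi'}$ is crystalline at $p$, with Hodge--Tate cocharacter $\nu'+\delta$. It has a lift $\tilde r\colon\cG\to\mathrm{GSpin}_{2g+1}$, with spinor norm $\chi^{-(b+m+|\nu'|-2j)}$, such that the semisimplification of $\IH^*_{\psi'}$ is a subrepresentation of $\spin\circ\,\tilde r$. The Hecke operators act on $\IH^*_{\psi'}$ by scalars. If $\nu'$ is regular, then $r_{\psi'}$ is pure of weight zero.
\end{theorem}

For $\psi$ itself the spin representation is $\bigoplus_i\wedge^i\rho$. By purity,
\begin{equation}\label{eq:IH}
(\IH^{b+i}_\psi)^{\mathrm{ss}}\subseteq\wedge^i\rho.
\end{equation}

Let $U$ be the preimage of $\cA_g$ in the spectrum of the completion of the Satake compactification along its zero-dimensional cusp. It is defined over any base ring. Its geometric cohomology is the stalk at the cusp of the derived pushforward from $\cA_g$. Over $\CC$ this is the cohomology of $\Gamma_P$. The toroidal compactifications of \cite{FC} show that it is invariant under specialization to characteristic $q\ne p$, as are $H^*(\cA_g)$ and $H_c^*(\cA_g)$.

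The summands of \eqref{eq:kostant} correspond to sets of entries of $\nu+\delta$ whose signs are changed. By Pink's theorem \cite{Pink}, $\cG$ acts on a summand of $H^*(U;\VV_\nu(j))$ through $\chi^{j-e}$, where $e$ is the sum of these entries. This holds for every $\nu$. For our weight, the Jacquet--Shalika theorem gives
\[
H^*(U;\VV)_\psi=B\oplus B'.
\]
Here $B$ comes from the entries $(w_i-1)/2$, with $\ell(w)=m^2$. It is a copy of $H^+$ or $H^-$, starting in degree $b$, with trivial Galois action. The summand $B'$ comes from the entries $(w_i+1)/2$. It starts in degree $b+m$ and has weight $2m$.

\begin{lemma}\label{lem:boundary}
Suppose that $\psi'=\psi$, or that $\fp$ is admissible and $\psi'$ is congruent to $\psi$. Then, for any $\nu'$, we have $H_c^*(\cA_g;\VV_{\nu'})_{\psi'}\cong H^*(\cA_g,U;\VV_{\nu'})_{\psi'}$.
\end{lemma}

\begin{proof}
By the stratification of the Borel--Serre boundary, it suffices to show that $\psi'$ does not occur in the cohomology of a proper standard parabolic other than $P$. Such a parabolic has a Levi factor $\GL_n$ with $0<n<g$. By \cite{Fra,Art}, the standard parameter of $\psi'$ would be $\tau\boxplus\tau^\vee\boxplus\tau_0$ with $\tau$ on $\GL_n$. For $\psi$ this contradicts the Jacquet--Shalika theorem. In the second case, the Galois representation of $\tau$ \cite{Sch} would give a decomposition
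\[
\bar\rho\oplus\bar\rho^\vee\oplus1\cong\bar r\oplus\bar r^\vee\oplus\bar r_0
\]
with $\dim\bar r=n$. This is impossible when $\bar\rho$ is irreducible.
\end{proof}

Let $\omega$ be the determinant of the Hodge bundle and $\lambda=c_1(\omega)$. Set
\[
\cE:=H_c^{b+2}(\cA_g;\VV)_\psi,\qquad\cP:=H_!^{b+2}(\cA_g;\VV)_\psi.
\]
Fix a generator $v_0\in B^b$, and identify $E$ with $B^{b+1}$ by acting on $v_0$. Write $(\,,\,)$ for the Poincar\'e pairing on interior cohomology. It is symmetric in even degrees.

\begin{proposition}\label{prop:sequence}
The space $H^b(\cA_g;\VV)_\psi$ is spanned by a Galois-invariant class $v$ that restricts to $v_0$. There is an exact sequence
\begin{equation}\label{eq:extension}
0\longrightarrow E\longrightarrow\cE\longrightarrow\cP\longrightarrow0.
\end{equation}
The class $\lambda v$ lies in $\cP$, the sequence splits over its span, and $(\lambda v,\lambda^{m-1}v)\neq0$.
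\end{proposition}

\begin{proof}
The constant term of the level one Eisenstein series induced from $\pi|\det|^s$ involves
\[
\frac{L(s,\pi)\,L(2s,\pi,\wedge^2)}{L(s+1,\pi)\,L(2s+1,\pi,\wedge^2)}.
\]
This has a pole at $s=\frac12$, by (i) and (iii). The residues embed $J$ in the square-integrable automorphic forms for $\Gamma$ with eigenvalues $\psi$. Their constant term along $P$ is the inclusion $J\subset I$, and their other proper constant terms vanish. The map $H^*(I)\to B\otimes\CC$ is surjective by Section~\ref{sec:real}, and $H^b(J)\to H^b(I)$ is bijective by Lemma~\ref{lem:induction}. Hence some square-integrable class restricts to $v_0$; this is a case of a theorem of Rohlfs and Speh \cite{RS}.

By Zucker's conjecture, proved by Looijenga and Saper--Stern, this class comes from $\IH^b_\psi$. The latter is a line by \eqref{eq:IH}. Thus there are no interior classes in degree $b$, and Lemma~\ref{lem:boundary} gives $H^b(\cA_g;\VV)_\psi\cong B^b$.

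The group $H^{b+1}(\cA_g;\VV)$ has positive weights, so it maps to zero in $H^{b+1}(U;\VV)_\psi=E$. This gives \eqref{eq:extension}. The class $\lambda$ extends to the Satake compactification and lifts uniquely to cohomology relative to the cusp, which is a point. The product of this lift with $v$ spans a copy of $F(-1)$ in $\cE$ that lifts $\lambda v$. The last assertion is the hard Lefschetz theorem for the line $\IH^b_\psi$.
\end{proof}

Normalize the pairing so that $(\lambda v,\lambda^{m-1}v)=1$, and set
\[
\mu(x):=(x,\lambda^{m-1}v),\qquad M:=\ker\mu\subset\cP(1),\qquad\langle x,y\rangle:=-2m(m-1)\,(x,\lambda^{m-2}y).
\]
Then $\cP(1)=F\lambda v\oplus M$, and we write $\pr$ for the projection to $M$. By \eqref{eq:IH},
\begin{equation}\label{eq:Mss}
(M\otimes K)^{\mathrm{ss}}\subseteq\ad^+\rho.
\end{equation}
For $\phi\in E^\vee$, let $c_\phi\in\Ext^1(M,F(1))$ be obtained from \eqref{eq:extension} by pushout along $\phi$. We use the same symbol in each realization.

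\subsection{The real regulator}

We now show that these extensions are independent. For a related use of Eisenstein series to detect nonsplit extensions, see \cite{Ski}. The local analysis for a single factor $\mathrm U(1,1)$ appears in \cite{Mun}.

\begin{proposition}\label{prop:hodge}
The map $\phi\mapsto c_\phi$ is an isomorphism $E^\vee\otimes\RR\to\Ext^1_{\mathrm{MHS}}(M\otimes\RR,\RR(1))$.
\end{proposition}

\begin{proof}
The target has dimension $h^{0,0}(M)$. This is at most $m-1$, by \eqref{eq:Mss} and the Hodge--Tate comparison. It therefore suffices to prove injectivity. If $c_\phi=0$, then $\phi$ extends to a morphism of mixed Hodge structures $\cE\to\RR(0)$, which kills $\Fil^1$ and $\overline{\Fil}{}^1$. So it suffices to show that
\[
E\otimes\CC\subseteq\Fil^1\cE+\overline{\Fil}{}^1\cE.
\]

Let $Z_i\subset Z$ be the functions of the $i$th variable. The images of the lines $H^1(Z_i)$ span $H^1(Z)$. By Lemma~\ref{lem:induction}, $E\otimes\CC$ is thus spanned by classes of cocycles $\eta$ of degree $b+1$ with values in the modules $\cR Z_i\subset I$.

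The quotient $Z_i/\CC$ is the sum of a holomorphic and an antiholomorphic discrete series. Hence $\cR Z_i$ has three composition factors, all of them unitary Vogan--Zuckerman modules, and their cochain complexes have zero differential. We index Hodge types by combining those of forms and coefficients, so that $v$ has type $(0,0)$. By \cite[Proposition~6.19]{VZ}, the cochains of $J$ vanish in degree $b+1$ and have type $(1,1)$ in degree $b+2$. Those of the other two factors have types $(1,0)$ and $(0,1)$ in degree $b+1$. It follows that $\eta=\eta^{1,0}+\eta^{0,1}$, and that $d\eta^{1,0}=-d\eta^{0,1}$ has values in $J$ and type $(1,1)$. Let $\Omega$ be the residual form on $\cA_g$ with this constant term.

Let $f$ be a smooth function of the determinant of the imaginary part on Siegel space, equal to $0$ below some large value and to $1$ above a larger one. For a $\Gamma_P$-invariant form $\eta'$, let $\Theta(\eta')$ be the locally finite sum of the translates of $f\eta'$ over $\Gamma_P\backslash\Gamma$. Consider the closed forms
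\[
\Omega_1=\Omega-d\Theta(\eta^{1,0}),\qquad\Omega_2=\Omega+d\Theta(\eta^{0,1}).
\]
Each is the sum of a smooth truncation of $\Omega$ and a pseudo-Eisenstein series with cuspidal data. Hence each is rapidly decreasing \cite[I.2.13 and II.1]{MW} and defines a class in $H_c^{b+2}$.

The form $\Omega_1$ lies in $\Fil^1$. Classes in $\Fil^m$ in the complementary degree are represented by logarithmic forms in $\Fil^m$. These have moderate growth, and their products with $\Omega_1$ vanish, since top-degree forms have type $(m,m)$. By Poincar\'e duality, $[\Omega_1]\in\Fil^1$. Likewise $[\Omega_2]\in\overline{\Fil}{}^1$. Finally, $\Omega_2-\Omega_1=d\Theta(\eta)$ represents the image of $[\eta]$ under the boundary map, as one sees by unfolding its pairing with a closed form. Projecting to $\cE$ completes the proof.
\end{proof}

\subsection{Higher Chow cycles}

Let $A$ be the $|\nu|$-fold fiber power of the universal abelian variety with level three structure, regarded as a variety over $\QQ$. Let $\overline A$ be a smooth projective toroidal compactification \cite[Chapter~VI]{FC}. The groups $H^{b+i}(\cA_g;\VV)$ are direct summands of $H^{2j+i}(A)(j)\otimes F$, and similarly with supports. The map $H_c^*(A)\to H^*(\overline A)$ kills $E$ for reasons of weight, and it embeds $M$ in $H^{2j+2}(\overline A)(j+1)\otimes F$. The regulators of a class in $\mathrm{CH}_j(\overline A,1)$ are extensions of $H^{2j+2}(\overline A)(j+1)$ by $\QQ(1)$, and we restrict them to $M$.

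\begin{proposition}\label{prop:chow}
There is a linear map $z\colon E^\vee\to\mathrm{CH}_j(\overline A,1)\otimes F$ such that $z(\phi)$ has regulator $c_\phi$ in the Hodge realization and in every \'etale realization.
\end{proposition}

\begin{proof}
Let $D\subset\overline A$ be the preimage of the zero-dimensional cusps. It is proper, and it is stratified by split tori over $\QQ(\zeta_3)$. So its motive is mixed Tate over this field. The composite
\[
H^{2j+1}(D)(j)\longrightarrow H^{2j+1}(A|_U)(j)\longrightarrow E\xrightarrow{\ \phi\ }F
\]
is rational in the Betti realization and is Galois-equivariant. Over a number field, mixed Tate motives form an abelian category with $\Ext^2=0$, and the $p$-adic realization is fully faithful because it is injective on $\Ext^1$, by the theorems of Borel and Soul\'e; see \cite[\S\S1--2]{DG}. Hence the composite is the class of an element of $\mathrm{CH}_j(D,1)\otimes F$. Choose these elements linearly in $\phi$, and let $z(\phi)$ be the pushforward to $\overline A$.

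By \cite[\S9]{Jan}, the regulator of $z(\phi)$ on $\ker(H^{2j+2}(\overline A)\to H^{2j+2}(D))$ is the pushout, along the displayed composite, of the extension given by $H^{2j+2}(\overline A,D)$. The sequence of the pair $(\overline A,D)$ maps to that of $(A,A|_U)$, and then to \eqref{eq:extension}, inducing the identity on $\cP$. Thus this pushout restricts to $c_\phi$ on $M$.
\end{proof}

We define $L_\pi:=z(E^\vee)$. By Proposition~\ref{prop:hodge}, the map $z$ is injective, so $L_\pi^\vee=E$. The fiber powers of level prime to $p$ have compactifications with good reduction, so $\cE\otimes K$ is a representation of $\cG$ that is crystalline at $p$ \cite[Chapter~VI]{FC}. Hence $c_\phi\in H^1_f(\QQ,M^\vee(1)\otimes K)$.

\section{Hecke correspondences in characteristic \texorpdfstring{$q$}{q}}\label{sec:modq}

For the rest of the paper, $\fp$ is admissible, and $K$ contains the eigenvalues of all elements of $\rho(\cG)$. Choose a prime $N\geq3$ that is a primitive root modulo $p$. Since $p>2g+1$, the order of $\GSp_{2g}(\ZZ/N)$ is prime to $p$. Constructions with integral coefficients on the stack $\cA_g$ are made at level $N$, and we then take invariants. We exclude the primes $q=p,N$, and use our basis of $\ZZ_p(1)$ to regard $\lambda$ as an operator on geometric cohomology.

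\subsection{The congruence relation}\label{sec:congruence}

Fix $\fq\mid q$. Over $\FF_q$, consider the moduli space of pairs $(A,G)$, where $A$ is a principally polarized abelian variety and $G\subset A[q]$ is a Lagrangian subgroup scheme. It has proper maps $p_1(A,G)=A$ and $p_2(A,G)=A/G$ to $\cA_g$, which are finite and flat over the ordinary locus. Let $C_k$ be the closure of the locus where $A$ is ordinary and the \'etale quotient $G^\et$ has order $q^k$.

The isogeny identifies the two pullbacks of any local system attached to a representation of $\GSp_{2g}(\ZZ_p)$. Thus the fundamental class of $C_k$ defines an operator $h_k=p_{1*}p_2^*$ on its cohomology, with or without compact supports. The operator $h_0$ is $\Fr_\fq$, and $h_g$ is induced by Verschiebung. Both are invertible integrally.

We use the congruence relation of Faltings and Chai \cite[Chapter~VII]{FC} in the following form. Let $s_k$ be the $k$th elementary symmetric polynomial. On rational cohomology with coefficients in $\VV_{\nu'}(j)$, the rule $x_0s_k(x_1,\ldots,x_g)\mapsto h_k$ defines an action of the Hecke algebra of the Siegel Levi subgroup,
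\[
\TT_\fq=K[x_0^{\pm1},x_1^{\pm1},\ldots,x_g^{\pm1}]^{\mathfrak S_g},
\]
where $\mathfrak S_g$ permutes $x_1,\ldots,x_g$. The symmetric polynomials in the $x_i+x_i^{-1}$ act as the Hecke operators at $q$. Thus, on a $\psi'$-eigenspace, $1$ and the $x_i^{\pm1}$ are the eigenvalues of $r_{\psi'}(\Fr_\fq)$. Moreover,
\begin{equation}\label{eq:central}
x_0^2x_1\cdots x_g=q^{b+m+|\nu'|-2j}.
\end{equation}

For an integer $a$, set
\[
D_{\fq,a}:=\sum_{i=1}^g(x_i^a-x_i^{-a})\in\TT_\fq.
\]
This is an integral polynomial in the $h_k/h_0$ and $h_k/h_g$, so these operators are bounded. Passing to dual isogenies shows that the Poincar\'e adjoint of $h_k$ is $h_{g-k}$, times a scalar independent of $k$. Hence adjunction inverts $x_1,\ldots,x_g$, and $D_{\fq,a}$ is skew-adjoint.

\subsection{A root of the Hodge bundle}

In this subsection and the next, assume $q\equiv1\bmod p$.

\begin{lemma}\label{lem:root}
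There is a proper map $C_k'\to C_k$ and a line bundle $\cL$ on $C_k'$ with
\[
\cL^{q-1}\cong p_1^*\omega\otimes p_2^*\omega^{-1}.
\]
The ordinary locus is dense in $C_k'$, and is finite \'etale of degree prime to $p$ over that of $C_k$. On it, $\cL$ is associated with the $\FF_q^\times$-torsor
\[
\tau=\det(G^\et)\otimes\det(A[q]^\et/G^\et)^{-1}.
\]
\end{lemma}

\begin{proof}
Over the ordinary locus, choose complete flags in $G^\et$ and in the multiplicative part of $G$. This is a finite \'etale cover of degree congruent to $k!\,(g-k)!$ modulo $p$. Let $C_k'$ be its closure in the proper $C_k$-scheme of complete flags of finite locally free subgroups of $G$.

On $C_k'$ the isogeny is a composite of $g$ isogenies of degree $q$. By Oort--Tate theory \cite{OT}, the $i$th kernel is a divisor $x^q=ax$ in a line bundle $\cL_i$, so its co-Lie complex is $[\cL_i^{-q}\to\cL_i^{-1}]$. This complex is also the cone of the pullback map on the Hodge bundles of the two abelian schemes. Taking determinants gives the required isomorphism for $\cL=\bigotimes_i\cL_i$.

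Where the $i$th kernel is \'etale, $\cL_i$ is the line bundle associated with it. Where it is multiplicative, $\cL_i$ is the inverse of the line bundle associated with its Cartier dual. Since $G$ is Lagrangian, the Cartier dual of its multiplicative part is $A[q]^\et/G^\et$. This gives the last assertion.
\end{proof}

From now on, $p_{1*}$ denotes pushforward from $C_k'$, divided by the degree of $C_k'$ over $C_k$. The projection formula gives
\begin{equation}\label{eq:commutator}
[\lambda,h_k]=(q-1)\,p_{1*}\bigl(c_1(\cL)\,p_2^*(-)\bigr),
\end{equation}
and a second commutator introduces a second factor $(q-1)c_1(\cL)$. By the Leibniz rule,
\begin{equation}\label{eq:orders}
[\lambda,D_{\fq,a}]=O(q-1),\qquad[\lambda,[\lambda,D_{\fq,a}]]=O((q-1)^2)
\end{equation}
on $H^*(\cA_g;\VV)$.

\subsection{Frobenius on the extension}

By \eqref{eq:commutator}, the class
\[
y_k:=\frac{[\lambda,h_k]\,v}{q-1}\in\cP(1)
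\]
is bounded. It is fixed by the arithmetic Frobenius $\varphi=\Fr_\fq^{-1}$. For any bounded $y\in\cP(1)$ fixed by $\varphi$, choose a bounded lift $\hat y\in\cE(1)$ and set
\[
\partial_\fq y:=(\varphi-1)\hat y\in E(1).
\]
This is well defined up to $O(q-1)$, since $\varphi$ acts on $E(1)$ by $q$.

\begin{proposition}\label{prop:local}
We have $\partial_\fq y_k=\pm2\,\dot T_kv_0+O(q-1)$, with a sign independent of $\fq$ and $k$.
\end{proposition}

\begin{proof}
We use integral coefficients, and allow ourselves to multiply $v$ by a power of $p$ independent of $q$. Lift $v$ to a class $\tilde v$ in the absolute cohomology of $\cA_g$ over $\FF_q$. Then
\[
\tilde y=p_{1*}\bigl(c_1(\cL)\,p_2^*\tilde v\bigr)\in H^{b+2}(\cA_{g,\FF_q};\VV(1))
\]
has geometric image $y_k$. Regard $\tau$ as a class of degree one with coefficients in $\ZZ_p(1)/(q-1)$. On the ordinary locus, $c_1(\cL)$ is the Bockstein of $\tau$, up to a universal sign. Since $U$ maps to the ordinary locus, $\tilde y|_U$ is, up to the same sign, the Bockstein of
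\[
\zeta=p_{1*}(\tau\,p_2^*\tilde v)|_U\in H^{b+1}\bigl(U_{\FF_q};\VV(1)/(q-1)\bigr).
\]

We first identify the geometric image of $\zeta$. Over $U$, and over any base ring, Mumford's construction presents $A$ as the quotient of a torus $T$ by a lattice $Y$ \cite[Chapter~III]{FC}. It gives an exact sequence
\[
0\to T[q]\to A[q]\to q^{-1}Y/Y\to0.
\]
The Lagrangians $G$ whose image $Y'/Y$ has dimension $k$ form a finite flat cover of $U$, which in characteristic $q$ is the restriction of $C_k$. The quotient $A/G$ is again totally degenerate, with period lattice $Y'$, so $p_2$ maps this cover to $U$. The torsor $\tau$ extends to it as $\det(Y'/Y)^2\otimes\det(q^{-1}Y/Y)^{-1}$.

Thus the operator $p_{1*}(\tau\,p_2^*(-))$ on the cohomology of $U$ is defined in mixed characteristic. Finite flat traces commute with base change, so we may compute it over $\CC$. There it is a derived Hecke operator for $\Gamma_P$. The monodromy of $\det Y$ is $\pm1$ and $p$ is odd, so its class is twice that of $\det(Y'/Y)$. By Lemma~\ref{lem:levi}, the $E$-component of the geometric image of $\zeta$ is $2\dot T_kv_0+O(q-1)$.

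It remains to compare this component with $\partial_\fq y_k$. Represent the restriction map on geometric cohomology with coefficients in $\VV(1)$ by a map of torsion-free complexes with an action of $\varphi$. Absolute cohomology is computed by pairs of cochains, with differential
\[
d(a,a')=(da,\ (\varphi-1)a-da').
\]
After scaling $v$, the geometric image of $\zeta$ lifts to an integral class. So $\zeta$ is represented by $(\zeta_1,\zeta_0)$ with $d\zeta_1=0$ and $(\varphi-1)\zeta_1-d\zeta_0=(q-1)\eta$, and its Bockstein is $(0,\eta)$. Since $\varphi-1=q-1$ on $E(1)$, the classes $[\eta]$ and $[\zeta_1]$ have the same $E$-component.

Represent $\tilde y$ by $(a,a')$. On $U$ we have $(a,a')=\pm(0,\eta)+d(c,c')$ for some cochains $c$ and $c'$. Then $(a,c)$ is a cocycle for the pair $(\cA_g,U)$, whose differential is $(a,c)\mapsto(da,a|_U-dc)$. In this relative complex,
\[
(\varphi-1)(a,c)=d(a',-c')\mp(0,\eta).
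\]
The $\psi$-component of $(a,c)$ is a bounded lift of $y_k$ to $\cE(1)$, and the proposition follows.
\end{proof}

\subsection{The Tate classes}

Call $\sigma\in\cG$ \emph{regular} if $\rho(\sigma)^2$ has distinct eigenvalues. Suppose $\Fr_\fq$ is regular. The eigenvalues of $\Phi=\rho(\Fr_\fq)$ come in pairs $a_i,a_i'$ with $a_ia_i'=q$. Let $\varepsilon_i$ be the projector onto the $i$th pair of eigenlines. For $X$ commuting with $\Phi$, set $X_i=\frac12\tr(\varepsilon_iX)$. For any $X\in\End\rho$, write $X^\circ$ for its orthogonal projection to $\ad^+\rho$.

The algebra $\TT_\fq$ acts on $v$ and on $\cP$ through its fiber over $\psi$. This fiber is reduced, since the eigenvalues of $\Phi$ and their inverses are all distinct. By \eqref{eq:central}, each of its characters is obtained by inverting some subset of the eigenvalues of $\Phi$ to get $x_1,\ldots,x_g$, and then $x_0$ is the product of this subset, up to sign. All eigenvalues of $\Phi$ have absolute value $q^{1/2}$. On $v$ we have $x_0=1$, so the subset is empty. On $\lambda v$ we have $x_0=q$, so by regularity the subset is a pair $\{a_i,a_i'\}$. Hence there is a decomposition
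\[
\lambda v=u_1+\cdots+u_m,
\]
where $\TT_\fq$ acts on $u_i$ through the character with $x_0=q$ that inverts $a_i$ and $a_i'$. For $X$ commuting with $\Phi$, set $u(X)=\sum_iX_iu_i$.

\begin{lemma}\label{lem:tate}
Suppose $\Fr_\fq$ is regular.
\begin{enumerate}
\item If $X=\Phi^a-\Phi^{-a}$, then $D_{\fq,a}v=(\tr X)v$ and $D_{\fq,a}u_i=(\tr X-4X_i)u_i$.
\item If $q\equiv1\bmod p$, then $y_k=u(Y_k)$, for an integral matrix $Y_k$ with $Y_k^\circ=2t_k^\circ+O(q-1)$.
\item Let $q\equiv1\bmod p$, and let $\Fr_\fq$ range over a compact set of regular elements. Then the $u_i$ are bounded, and
\[
\mu(u_i)=\frac1m+O(q-1),\qquad(u_i,\lambda^{m-2}u_l)=\frac{1-\delta_{il}}{m(m-1)}+O(q-1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the description of the characters. For (2), the eigenvalue of $\sum_kh_kz^k$ on $v$ is $\prod_l(1+a_lz)(1+a_l'z)$. On $u_i$, the $i$th factor is replaced by $(a_i+z)(a_i'+z)$, which exceeds it by $(q-1)(1-z^2)$. Hence $y_k=u(Y_k)$, where
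\[
\sum_kY_kz^k=-\frac{(1-z^2)\det(1+z\Phi)}{(1+z\Phi)(1+z\Phi^*)}
\]
and $\Phi^*=q\Phi^{-1}$ is the symplectic adjoint. Now compare with \eqref{eq:tk}, using
\[
\frac{z\Phi}{1+z\Phi}+\frac{z\Phi^*}{1+z\Phi^*}-1=-\frac{1-qz^2}{(1+z\Phi)(1+z\Phi^*)}.
\]
This shows that $Y_k$ is congruent modulo $q-1$ to $t_k+t_k^*$ plus a scalar.

For (3), take $D=D_{\fq,a}$ and $X=\Phi^a-\Phi^{-a}$ with $1\leq a<m$. Then
\[
X_i=\tfrac12(1-q^{-a})(a_i^a+a_i'^a),
\]
and $(1-q^{-a})/(q-1)$ is a unit. By the Vandermonde determinant, the $m-1$ vectors $(X_i)_i/(q-1)$, together with $(1,\ldots,1)$, are the rows of a matrix with bounded inverse. Since $[\lambda,D]v=4u(X)$ is $O(q-1)$ by \eqref{eq:orders}, the $u_i$ are bounded.

The second estimate in \eqref{eq:orders} gives
\[
[\lambda^{m-1},D]v=(m-1)\lambda^{m-2}[\lambda,D]v+O((q-1)^2).
\]
Pair this with $u_l$, using part (1), the skew-adjointness of $D$, and $\tr X=2\sum_iX_i$. We obtain
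\[
\sum_iX_i\Bigl((1-\delta_{il})\mu(u_l)-(m-1)(u_l,\lambda^{m-2}u_i)\Bigr)=O((q-1)^2).
\]
The same sum vanishes when every $X_i$ is replaced by $1$. So each expression in parentheses is $O(q-1)$. By symmetry of the pairing, the $\mu(u_l)$ agree up to $O(q-1)$. Their sum is $1$, and (3) follows.
\end{proof}

\section{Congruences between weights and the reciprocity law}\label{sec:weights}

It remains to show that the classes $\pr u_i$, defined separately for each $\fq$, are the images of the projectors $\varepsilon_i$ under a single map. The goal of this section is the following statement, which includes Theorem~\ref{thm:extension}(2).

\begin{proposition}\label{prop:isometry}
There is a Galois-equivariant isomorphism $\iota\colon\ad^+\rho\to M\otimes K$ such that $\langle\iota X,\iota X'\rangle=\tr(XX')$. For $q$ outside a set of density zero, $\Fr_\fq$ is regular and
\[
\pr u_i=\iota(\varepsilon_i^\circ)+O(q-1)\qquad(1\leq i\leq m).
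\]
\end{proposition}

We will use some standard facts about a semisimple representation of $\cG$ that is crystalline at $p$. The Zariski closure of its image is connected, because the component group is the Galois group of an everywhere unramified extension of $\QQ$. This closure contains the Hodge--Tate cocharacter. The preimage in $\cG$ of a proper closed subvariety has measure zero.

Call $\sigma\in\cG$ \emph{generic} if $\rho(\sigma)^2\oplus\rho(\sigma)^{-2}$ has distinct eigenvalues. Since the Hodge--Tate weights of $r_\psi$ are distinct, the generic elements form an open set of full measure. The closure of $\rho(\cG)$ is the product of the scalars and its derived group, and $\rho$ has multiplier $\chi^{-1}$. So the regular elements are dense in $\ker\chi$, and by Burnside's theorem their images span $\End\rho$.

\begin{lemma}\label{lem:rigid}
Let $Q$ be a $\cG$-invariant bilinear form on $\End\rho$. If $Q$ vanishes on the centralizer of $\rho(\sigma)$ for every regular $\sigma\in\ker\chi$, then $Q=0$.
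\end{lemma}

\begin{proof}
By invariance, $\rho(\sigma)$ is orthogonal to the other eigenspaces of conjugation by $\rho(\sigma)$. So it lies in the kernel of $Q$. These elements span $\End\rho$.
\end{proof}

\subsection{Continuity of Lefschetz numbers}

Let $\TT$ be the $\cO$-algebra of Hecke operators for $\Sp_{2g}$ at primes other than $p$ and $N$. A \emph{word} is an $\cO$-linear combination of products of elements of $\TT$, elements of $\cG$, and operators $h_k$, $h_0^{-1}$, and $h_g^{-1}$ at arbitrary primes $\fq\nmid pN$. By specialization, words act on the geometric cohomology of $\cA_g$ in characteristic zero.

\begin{lemma}\label{lem:lefschetz}
For every $n$ there is a regular weight $\nu'$ such that the $2^g$ sums $\sum_i\pm(\nu'+\delta)_i$ are distinct, and every word has the same Lefschetz number modulo $p^n$ on $H^*(\cA_g;\VV)$ and on $H^*(\cA_g;\VV_{\nu'}(j))$.
\end{lemma}

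\begin{proof}
The symplectic Jacobi--Trudi formula expresses the character of the representation of highest weight $\nu'$ as a determinant. Its entries are integral combinations of the multiplier and the traces on symmetric powers of degrees $\nu_i'+c$, for fixed integers $c>-2g$. These traces satisfy a linear recurrence with unit constant term in degrees greater than $-2g$. So they are periodic modulo $p^n$, uniformly on $\GSp_{2g}(\ZZ_p)$. Choose $\nu'$ congruent to $\nu$ modulo the period, with entries far enough apart to satisfy the other conditions. The two characters then agree modulo $p^n$.

Choose stable lattices in both representations, and a finite quotient $G_n$ of $\GSp_{2g}(\ZZ_p)$ through which both actions factor modulo $p^n$. Let $R_n=(\cO/p^n)[G_n]$, and let $C$ be the cohomology complex of the local system attached to $R_n$. It is a perfect complex of $R_n$-modules \cite[Rapport, \S4]{SGA}. The cohomology with coefficients in any $R_n$-module is obtained from $C$ by derived tensor product. The operators above are natural in the coefficients, so a word acts on $C$ compatibly with these identifications.

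This endomorphism has a Hattori--Stallings trace in $R_n/[R_n,R_n]$. Its Lefschetz number modulo $p^n$ in either weight is the value of the corresponding character on this trace. The lemma follows.
\end{proof}

\subsection{A bilinear form}

For a pair $\xi=(\fq,a)$, write $\sigma_\xi=\Fr_\fq^a$. For $\sigma\in\cG$, write $X(\sigma)=\rho(\sigma)-\rho(\sigma)^{-1}$. If $\sigma$ is generic, then the matrices $X(\sigma^a)$, for $1\leq a\leq g$, form a basis of the centralizer of $\rho(\sigma)$, again by the Vandermonde determinant. In particular, the $X(\sigma)$ span $\End\rho$.

The off-diagonal blocks of $D_\xi$ on $K\lambda v\oplus M$ are the bounded vectors and functionals
\[
e_\xi:=\pr(D_\xi\lambda v)\in M,\qquad\ell_\xi:=\mu\circ D_\xi\in M^\vee.
\]
They are equivariant for the action of $\cG$ on the primes $\fq$.

\begin{proposition}\label{prop:bilinear}
There is an invariant bilinear form $Q$ on $\End\rho$, and there are sets $\Sigma_n$ of primes of density one, such that
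\[
\ell_\xi(e_{\xi'})=Q\bigl(X(\sigma_\xi),X(\sigma_{\xi'})\bigr)+O(p^n)
\]
whenever the primes of $\xi$ and $\xi'$ lie over $\Sigma_n$.
\end{proposition}

\begin{proof}
We first express the left side as a Lefschetz number. The weight-two part of $H^*(\cA_g;\VV)_\psi$ is $\cP$, because $H_!^{b+i}$ has weight $i$ and the boundary has weights $0$ and $2m>2$. So some $\theta_0\in\TT\otimes K[\cG]$, built from Hecke operators and one Frobenius element, acts on $H^*(\cA_g;\VV)$ as a projector onto $\cP$.

By \eqref{eq:Mss}, connectedness of monodromy, and Schur's lemma, $M$ has no one-dimensional constituent. Hence some $\theta$ in the commutator ideal of $K[\cG]$ acts on $\cP$ as $\pr$. For $t\in\TT$, the operator
\[
w=t\,(1-\theta)\,D_\xi\,\theta\,D_{\xi'}\,\theta_0
\]
then has Lefschetz number $\psi(t)\ell_\xi(e_{\xi'})$ on $H^*(\cA_g;\VV)$. It is a word divided by a fixed power of $p$. Let $\nu'$ be as in Lemma~\ref{lem:lefschetz}. Multiplying $w$ by an element of $\TT$ that acts in both weights as the idempotent of the maximal ideal of $\psi$, we get
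\begin{equation}\label{eq:sum}
\psi(t)\,\ell_\xi(e_{\xi'})=\sum_{\psi'\equiv\psi}\sum_i(-1)^i\tr\bigl(w\mid H^i(\cA_g;\VV_{\nu'}(j))_{\psi'}\bigr)+O(p^n).
\end{equation}

Suppose $\psi'$ occurs in the cohomology of $U$. Then some product of $g$ eigenvalues of $r_{\psi'}(\Fr_q)$ has absolute value $q^e$, where $e$ is one of the signed sums in Lemma~\ref{lem:lefschetz}. These sums are nonzero, so $\psi'$ does not occur in $\IH^*$, by Theorem~\ref{thm:taibi}. By Lemma~\ref{lem:boundary}, the $\psi'$-part of cohomology embeds in the cohomology of $U$. There $\cG$ acts through an abelian quotient, so $\theta=0$. Such $\psi'$ contribute nothing to \eqref{eq:sum}.

For the remaining $\psi'$, the cohomology is interior. Its semisimplification is a subrepresentation $N_{\psi'}\subseteq\spin\circ\,\tilde r$, and by purity it lies in the middle degree. The Hodge--Tate weights of the spin representation are distinct. Hence, for $q$ in a set $\Sigma_n$ of density one, $\Fr_\fq^2$ has distinct eigenvalues in each of these finitely many spin representations. For $\sigma\in\cG$, the matrix $r_{\psi'}(\sigma)-r_{\psi'}(\sigma)^{-1}$ lies in $\mathfrak{so}_{2g+1}$. Set
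\[
D(\sigma):=-2\,d\!\spin\bigl(r_{\psi'}(\sigma)-r_{\psi'}(\sigma)^{-1}\bigr).
\]
This operator commutes with $\sigma$. It therefore preserves $N_{\psi'}$ when $\sigma$ has distinct eigenvalues, and hence for all $\sigma$ by continuity.

For $q\in\Sigma_n$, equation \eqref{eq:central} shows that the Frobenius eigenvalue $x_0$ determines $\{x_1,\ldots,x_g\}$. On the corresponding weight line of the spin representation, $D(\Fr_\fq^a)$ acts as $\sum_i(x_i^a-x_i^{-a})$. So $D_\xi$ and $D(\sigma_\xi)$ are the same polynomial in $\Fr_\fq$, and the trace of $w$ can be computed on $N_{\psi'}$. The sum in \eqref{eq:sum} is thus $Q_n(t;\sigma_\xi,\sigma_{\xi'})$, where
\[
Q_n(t;\sigma,\sigma'):=(-1)^{b+m}\sum_{\psi'}\psi'(t)\tr\bigl((1-\theta)D(\sigma)\theta D(\sigma')\theta_0\mid N_{\psi'}\bigr).
\]
This is continuous on $\cG\times\cG$. By \eqref{eq:sum} and the Chebotarev density theorem, the functions $Q_n(1;-,-)$ converge uniformly to a continuous function $Q_\infty$. Moreover,
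\begin{equation}\label{eq:limit}
Q_n(t;-,-)=\psi(t)Q_\infty+O(p^n),\qquad\ell_\xi(e_{\xi'})=Q_\infty(\sigma_\xi,\sigma_{\xi'})+O(p^n)
\end{equation}
for all $t\in\TT$ and all $\xi,\xi'$ over $\Sigma_n$.

It remains to show that $Q_\infty(\sigma,\sigma')$ is linear in $X(\sigma)$; the second variable is treated in the same way. Fix $\sigma'$, and extend $f=Q_\infty(-,\sigma')$ linearly to $K[\cG]$. The function $D(\sigma)$ is linear in $r_{\psi'}(\sigma)$, because the inverse of an orthogonal matrix is its transpose. So it kills the ideal generated by the polarized Cayley--Hamilton identities of $r_{\psi'}$. The coefficients of these identities are integral polynomials in the traces $\tr r_{\psi'}(\gamma)$. By Chebotarev, each such trace equals $\psi'(t)$ for a single $t\in\TT$, simultaneously for $\psi$ and the finitely many $\psi'$. By \eqref{eq:limit}, $f$ therefore factors through the Cayley--Hamilton quotient $R$ of $K[\cG]$ for the pseudocharacter $\tr r_\psi$.

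The constituents $r_1,r_2,r_3$ of $r_\psi$ are absolutely irreducible and have distinct weights. By \cite[Theorem~1.4.4]{BC}, $R$ is a generalized matrix algebra with diagonal blocks $\End r_i$. The kernel of $R\to\prod_i\End r_i$ thus has a finite filtration whose graded pieces are sums of the bimodules $\operatorname{Hom}(r_l,r_i)$ with $i\neq l$. On this kernel, conjugation by a Frobenius element has no eigenvalue of weight zero.

On the other hand, $\ell_{\gamma\xi}=\gamma\ell_\xi$. So $f$ is annihilated, under conjugation, by the characteristic polynomial of Frobenius on $M^\vee$, all of whose roots have weight zero. Hence $f$ vanishes on the kernel, and
\[
f(\sigma)=f_1(\rho(\sigma))+f_2(\rho(\sigma)^{-1})+c
\]
for linear functionals $f_1,f_2$ and a constant $c$. Since $f(\sigma^{-1})=-f(\sigma)$, we conclude that $f(\sigma)=\frac12(f_1-f_2)(X(\sigma))$. The resulting form $Q$ is invariant because $e_\xi$ and $\ell_\xi$ are equivariant.
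\end{proof}

\subsection{Proof of Proposition~\ref{prop:isometry}}

We first claim that
\begin{equation}\label{eq:Q}
Q(X,X')=\frac8m\tr(X^\circ X'^\circ).
\end{equation}
Let $\xi$ and $\xi'$ have the same prime $\fq$, with $\Fr_\fq$ regular. Set $X=X(\sigma_\xi)$, $X'=X(\sigma_{\xi'})$, and $\mu_i=\mu(u_i)$. Lemma~\ref{lem:tate}(1) gives $e_\xi=-4\pr u(X)$ and
\begin{equation}\label{eq:covariance}
\ell_\xi(e_{\xi'})=16\Bigl(\sum_i\mu_iX_iX_i'-\sum_i\mu_iX_i\sum_i\mu_iX_i'\Bigr).
\end{equation}
Fix a regular $\sigma\in\ker\chi$, and let $\sigma'$ be a generic element close to it. Choose primes over $\Sigma_n$ whose Frobenius elements tend to $\sigma'$. By Lemma~\ref{lem:tate}(3), along a subsequence the $\mu_i$ converge to numbers $1/m+O(\chi(\sigma')-1)$. By Proposition~\ref{prop:bilinear}, $Q$ is given by the right side of \eqref{eq:covariance}, with these numbers, on the span of the $X(\sigma'^a)$. This span is the whole centralizer of $\rho(\sigma')$. Letting $\sigma'$ tend to $\sigma$ gives \eqref{eq:Q} on the centralizer of $\rho(\sigma)$, and Lemma~\ref{lem:rigid} gives it in general.

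Let $d=\dim\ad^+\rho$. By \eqref{eq:Q}, we can choose $\sigma_1,\ldots,\sigma_d$ so that the functionals $Q(X(\sigma_l),-)$ are independent. Approximate each $\sigma_l$ by Frobenius elements over $\Sigma_n$, and pass to a subsequence along which the bounded functionals $\ell_\xi$ converge to some $\ell_l\in M^\vee$. After reindexing the sets $\Sigma_n$, we have
\[
\ell_l(e_\xi)=Q\bigl(X(\sigma_l),X(\sigma_\xi)\bigr)+O(p^n)
\]
for $\xi$ over $\Sigma_n$. Hence the $\ell_l$ are independent. Since $\dim M\leq d$ by \eqref{eq:Mss}, they form a basis of $M^\vee$. Define the isomorphism $\iota$ by $-4\ell_l(\iota X)=Q(X(\sigma_l),X)$. Then
\begin{equation}\label{eq:approx}
e_\xi=-4\,\iota\bigl(X(\sigma_\xi)^\circ\bigr)+O(p^n)
\end{equation}
for $\xi$ over $\Sigma_n$. As $e_\xi$ is equivariant, so is $\iota$.

Let $\Fr_\fq$ range over a compact open set of generic elements. On this set the valuation of $q-1$ is bounded, and each $\varepsilon_i$ is a combination of $X(\Fr_\fq),\ldots,X(\Fr_\fq^g)$ with bounded coefficients. Fix a lattice $\Lambda\subset M$, stable under $\cG$. For $n$ large enough and $q\in\Sigma_n$, equation \eqref{eq:approx} gives
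\[
\pr u_i-\iota(\varepsilon_i^\circ)\in(q-1)\Lambda.
\]
The measure of the compact open set can be taken arbitrarily close to one. So this relation holds for $q$ outside a set of density zero.

Finally, let Frobenius elements at such primes tend to a regular $\sigma\in\ker\chi$. Let $X,X'\in\ad^+\rho$ commute with $\rho(\sigma)$, so that $\sum_iX_i=\sum_iX_i'=0$. Lemma~\ref{lem:tate}(3) gives
\[
\langle\iota X,\iota X'\rangle=-2\sum_{i\neq l}X_iX_l'=2\sum_iX_iX_i'=\tr(XX').
\]
By Lemma~\ref{lem:rigid}, $\iota$ is an isometry. \qed

\subsection{Completion of the proofs}

Theorem~\ref{thm:extension} follows from Propositions~\ref{prop:sequence}, \ref{prop:hodge}, \ref{prop:chow}, and~\ref{prop:isometry}. Using $\iota$ and the trace form, we identify $M^\vee\otimes K$ with $\ad^+\rho\subset\ad^0\rho$. The \'etale regulator then becomes the map $\reg_\fp\colon L_\pi\to S$ that sends $z(\phi)$ to $c_\phi$.

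\begin{proof}[Proof of Theorem~\ref{thm:main}]
The action is that of Proposition~\ref{prop:action}, with $E=L_\pi^\vee$. Let $q\equiv1\bmod p$ be as in Proposition~\ref{prop:isometry}. Together with Lemma~\ref{lem:tate}(2), that proposition gives
\[
\pr y_k=\iota(Y_k^\circ)+O(q-1)=2\,\iota(t_k^\circ)+O(q-1).
\]
The extension splits over $\lambda v$, so Proposition~\ref{prop:local} yields
\[
\dot T_kv_0=\pm\,\partial_\fq\,\iota(t_k^\circ)+O(q-1).
\]
Replacing $\iota$ by $-\iota$ if necessary, we may take the sign to be positive.

By the definition of the extension class, $\phi(\partial_\fq\iota(t_k^\circ))$ is the value at $\varphi$ of the cocycle $\tr(t_kc_\phi)$. Evaluation at $\varphi$ is the Kummer isomorphism
\[
H^1(\FF_q,\cO(1))\cong\cO(1)/(q-1)=\FF_q^\times\otimes\cO.
\]
Thus $\dot T_k$ and $[q,k,\alpha]\circ\reg_\fp$ have the same value on $v_0$, up to $O(q-1)$. By Proposition~\ref{prop:action}, both are multiplication by elements of $E\otimes K$, to the same precision. So they agree on all of $H_\pi^*\otimes K$.
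\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ven}]
Let $S^\vee$ act through $\reg_\fp^\vee\colon S^\vee\to L_\pi^\vee\otimes K$. By Theorem~\ref{thm:main}, this action has the required relation to derived Hecke operators. A functional with values in $F$ on $\reg_\fp(L_\pi)$ maps to $L_\pi^\vee$, and so preserves $H_\pi^*$.

It remains to prove uniqueness. For $\sigma\in\ker\chi$, the functional $\kappa\mapsto\tr(\rho(\sigma)\kappa(\sigma))$ is well defined on $S$. Up to sign, it is a limit of functionals $[q,1,\alpha]$, with $r\to\infty$ and with $q$ in any given set of density one. So it suffices to show that these functionals span $S^\vee$.

Suppose they all vanish on $\kappa$. Comparing $\sigma$ with $\gamma\sigma$, for $\gamma\in\ker\rho$, gives $\tr(\rho(\sigma)\kappa(\gamma))=0$. Since the $\rho(\sigma)$ span $\End\rho$, the class $\kappa$ is inflated from $\rho(\cG)$. This group is open in its Zariski closure over $\QQ_p$, because $\rho$ is Hodge--Tate, and so it contains a scalar of infinite order. That scalar is central and acts on $\ad^0\rho(1)$ by a number different from $1$. Hence $H^1(\rho(\cG),\ad^0\rho(1))=0$, and $\kappa=0$.
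\end{proof}

\begin{thebibliography}{BLGGT}
\small
\bibitem[Art]{Art} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BW]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BCGP]{BCGP} F.~Brown, M.~Chan, S.~Galatius, and S.~Payne, \emph{Hopf algebras in the cohomology of $\cA_g$, $\GL_n(\ZZ)$, and $\SL_n(\ZZ)$}, arXiv:2405.11528.
\bibitem[Cas]{Cas} A.~Caspar, \emph{Realisations of Kummer--Chern--Eisenstein motives}, arXiv:math/0405324.
\bibitem[CL]{CL} G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.
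\bibitem[DHRV]{DHRV} H.~Darmon, M.~Harris, V.~Rotger, and A.~Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022).
\bibitem[DS]{DS} C.~Davidescu and A.~J. Scholl, \emph{Extensions in the cohomology of Hilbert modular varieties}, arXiv:2003.07827.
\bibitem[Del]{SGA} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, 1977.
\bibitem[DG]{DG} P.~Deligne and A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem[FC]{FC} G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fra]{Fra} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem[GV]{GV} S.~Galatius and A.~Venkatesh, \emph{Derived Galois deformation rings}, Adv. Math. 327 (2018).
\bibitem[Har]{Har} G.~Harder, \emph{Eisensteinkohomologie und die Konstruktion gemischter Motive}, Lecture Notes in Math. 1562, 1993.
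\bibitem[Jan]{Jan} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, 1990.
\bibitem[KV]{KV} A.~Knapp and D.~Vogan, \emph{Cohomological induction and unitary representations}, Princeton, 1995.
\bibitem[MW]{MW} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
\bibitem[Mol]{Mol} D.~Molin, \emph{On derived Galois deformation rings in characteristic $0$ and a conjecture of Venkatesh}, arXiv:2611.28988.
\bibitem[Mun]{Mun} S.~Mundy, \emph{A vanishing theorem for residual Eisenstein cohomology}, arXiv:2603.12472.
\bibitem[OT]{OT} F.~Oort and J.~Tate, \emph{Group schemes of prime order}, Ann. Sci. \'Ec. Norm. Sup\'er. 3 (1970).
\bibitem[PP]{PP} U.~Pal and S.~Payne, \emph{A Hopf algebra action on the cohomology of moduli of abelian varieties}, preprint, 2026.
\bibitem[PT]{PT} S.~Patrikis and R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
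\bibitem[Pin]{Pink} R.~Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math. Ann. 292 (1992).
\bibitem[PV]{PV} K.~Prasanna and A.~Venkatesh, \emph{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).
\bibitem[RS]{RS} J.~Rohlfs and B.~Speh, \emph{Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes}, Clay Math. Proc. 13 (2011).
\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Ski]{Ski} C.~Skinner, \emph{$L$-values and nonsplit extensions: a simple case}, Essent. Number Theory 3 (2024).
\bibitem[Ta\"i]{Tai} O.~Ta\"ibi, \emph{The Euler characteristic of $\ell$-adic local systems on $\cA_n$}, arXiv:2510.00656.
\bibitem[Ven]{Ven} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
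\bibitem[VZ]{VZ} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compos. Math. 53 (1984).
\end{thebibliography}

\end{document}
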